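\documentclass[11pt,leqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sS}{\mathsf S}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\FS}{\varphi^{\rm FS}}
\newcommand{\sL}{s^{\rm L}}
\newcommand{\Xw}{X^{\rm w}}

\begin{document}

\title{On Satake parameters for unipotent representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any connected reductive group over a finite extension of $\mathbb Q_p$. We extend Haines' Satake parameter from the parahoric-spherical representations of $G$ to all unipotent representations. We show that it gives both the Fargues--Scholze parameter and the semisimplified parameter of Lusztig and Solleveld, the latter up to the finite twist left open by its normalization. There is no restriction on $p$, on the type of $G$, or on its ramification. As a consequence, the unipotent discrete $L$-packets of semisimple groups are stable.
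\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\mathbb Q_p$, whose residue field $k$ has $q$ elements. Write $I_F\subset W_F$ for the inertia and Weil groups, and fix a geometric Frobenius element $\Phi$. For a connected reductive $F$-group $G$, put
$$
\cS(G)=[\widehat G^{I_F}\rtimes\Phi]_{\rm ss}/\widehat G^{I_F}.
$$
This is the variety of semisimple Langlands parameters which are \emph{unramified}, that is, given by $w\mapsto 1\rtimes w$ on $I_F$. Haines \cite{Ha15,Ha17} attached a Satake parameter in $\cS(G)$ to each irreducible representation of $G(F)$ having a vector fixed by a parahoric subgroup. Part (C) of his main theorem predicts that it is the Frobenius value of the Langlands parameter.

These representations account for only some of the unramified enhanced parameters. The whole set corresponds to the set $\Pi_{\rm u}(G/F)$ of irreducible \emph{unipotent} representations: those which contain a cuspidal unipotent representation of the reductive quotient of some parahoric subgroup. Indeed, Lusztig \cite{Lu95,Lu02}, Feng--Opdam--Solleveld \cite{FOS} and Solleveld \cite{So} constructed a bijection $\pi\mapsto(\phi_\pi,\rho_\pi)$ from $\Pi_{\rm u}(G/F)$ onto the $G$-relevant unramified enhanced parameters. For unramified $\phi:W_F\times{\rm SL}_2(\C)\to{}^LG$ write
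$$
s_\phi=\phi\big(\Phi,{\rm diag}(q^{-1/2},q^{1/2})\big)\in\cS(G),\qquad \sL(\pi)=s_{\phi_\pi}.
$$
On supercuspidal representations this bijection is defined by matching two classifications. On the other hand, Fargues and Scholze \cite{FS} attach a semisimple parameter $\FS_\pi$ to every irreducible $\pi$ by a geometric construction. We will prove the following theorem.

\begin{theorem}\label{main}
For every connected reductive group $G$ over $F$, Haines' Satake parameter extends to a canonical map $s:\Pi_{\rm u}(G/F)\to\cS(G)$ with the following properties.
\begin{enumerate}
\item[(A)] The parameter $\FS_\pi$ is unramified, and it equals $s(\pi)$ in $\cS(G)$.
\item[(B)] We have $s(\pi)=\sL(\pi\otimes\chi_\pi)$, where $\chi_\pi$ is pulled back from a weakly unramified character of $G_{\rm ad}(F)$. One can choose $\chi_\pi$ to be constant on Bernstein components and so that $\pi\mapsto\pi\otimes\chi_\pi$ permutes $\Pi_{\rm u}(G/F)$. In particular $s=\sL$ if $G$ is semisimple and simply connected.
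\item[(C)] The fiber of $s$ over $s_0$ is in bijection with the set of $G$-relevant unramified enhanced parameters $(\phi,\rho)$ such that $s_\phi=s_0$. The map $s$ is surjective if and only if $G$ is quasi-split.
\end{enumerate}
\end{theorem}

The twist in (B) is already present in the known characterization of $\pi\mapsto\phi_\pi$ \cite[Thm.~1]{So}. The theorem selects a normalization, $\pi\mapsto(\phi_{\pi\otimes\chi_\pi},\rho_{\pi\otimes\chi_\pi})$, whose semisimplification is exactly the Fargues--Scholze correspondence. The proof also gives the following result.

\begin{theorem}\label{stab}
Let $G$ be semisimple, and normalize the unipotent correspondence as just described. \textup{(}Nothing is changed if $G$ is simply connected.\textup{)} For every discrete unramified parameter $\phi$, the distribution $\sum_{\pi\in\Pi_\phi(G)}\dim(\rho_\pi)\,\Theta_\pi$ is stable.
\end{theorem}

We now compare these statements with earlier work. For parahoric-spherical $\pi$, part (A) is Haines' conjecture for the Fargues--Scholze correspondence, and it was proved by Q.~Li \cite{Li}. For inner forms of ${\rm GL}_n$ and ${\rm GSp}_4$, and for unitary and special orthogonal groups, $\FS_\pi$ has been compared with the classical correspondences; see \cite{FS,HKW,Pe,DHKZ,SW} and the references there. For tamely ramified $G$, with $p$ prime to the order of the Weyl group, Cotner and Feng \cite{CF} compute $\FS_\pi|_{I_F}$ for all supercuspidal $\pi$; see also \cite{Fu26}. The determinations of Frobenius in \cite{Co,CF} concern non-singular representations, and unipotent supercuspidal representations are singular unless $G$ is a torus. Takaya \cite{Ta} obtains equalities between Fargues--Scholze parameters on different inner forms, including some singular cases. To our knowledge, the Frobenius value of $\FS_\pi$ on unipotent representations was not known in general for exceptional or symplectic groups, even for large $p$.

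Theorem \ref{stab} is due to M{\oe}glin and Waldspurger \cite{MW} for ${\rm SO}_{2n+1}$ and large $p$. For general groups, stability of unipotent packets is still taken as a hypothesis in \cite{COk}. Our results do not cover local fields of positive characteristic, and they give no geometric meaning to $\rho_\pi$.

The proof starts from an idea of C.~Fu \cite{Fu25} and Hansen \cite{Han}: the character formula of Hansen--Kaletha--Weinstein \cite{HKW} implies that stable averaging respects Fargues--Scholze parameters. We apply this to a family of stable functions $f_x$ whose coefficients are the formal degrees of the unipotent discrete series, with $q$ replaced by a variable $x$. We then show that stable combinations of unipotent supercuspidal characters are orthogonal to every $f_x$. This forces each unipotent discrete series to share its Fargues--Scholze parameter with an Iwahori-spherical discrete series of the quasi-split form, and it forces their formal degrees to be proportional as functions of $x$. The principle that formal degrees detect unipotent $L$-packets goes back to Reeder \cite{Re}, and we use it in the form proved in \cite{FOS}.

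The article is organized as follows. In \S\S\ref{notation}, \ref{review} we fix notation and state what we use about the two correspondences. Stable averaging is treated in \S\ref{averaging}, and in \S\ref{DLsec} we compute its effect on Deligne--Lusztig functions for all $p$. Formal degrees are studied in \S\S\ref{fdsec}, \ref{heckesec}. The orthogonality statement is proved in \S\ref{cuspsec} and applied to the discrete series in \S\ref{discsec}. The two theorems are proved in \S\ref{proofsec}, and \S\ref{parahoric} checks that $s$ extends Haines' map.

\section{Notation and conventions}\label{notation}

Let $\Gamma$ be the absolute Galois group of $F$, let $L$ be the completed maximal unramified extension, and let $\sigma$ be its Frobenius automorphism. Let $F_n\subset L$ have degree $n$ over $F$ and residue field $k_n$. Representations are smooth and complex, and parabolic induction is normalized. We fix an isomorphism $\overline{\mathbb Q}_\ell\cong\C$ with $\ell\neq p$.

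The group of weakly unramified characters of $G(F)$ is $\Xw(G)=(Z(\widehat G)^{I_F})_\Phi$. In both correspondences, class field theory is normalized so that a weakly unramified character $\chi$ of a torus has parameter $\chi\rtimes\Phi$.

By \cite[\S5]{Ha15} the group $((\widehat G)_{\rm ad})^{I_F}$ is connected, so $((\widehat G)_{\rm sc})^{I_F}$ surjects onto it. This has two consequences. First, the fibers of $\cS(G)\to\cS(G_{\rm sc})$, written $s\mapsto\bar s$, are the $\Xw(G)$-orbits. Second, every unramified parameter of $G$ is an $\Xw(G)$-twist of the image of an unramified parameter of $G_{\rm ad}$.

For a parahoric subgroup $K$, let $K^+$ be its pro-unipotent radical. Let $\sG$ be a connected reductive $k$-group with Weyl group $W_\sG$. For $w\in W_\sG\sigma$, let $R^\sG_w$ be the Deligne--Lusztig character induced from the trivial character of a torus of type $w$. If $\xi$ is a linear combination of unipotent characters of $\sG(k)$, put
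\begin{equation}\label{delta}
\delta_\xi(x)=\frac{(-1)^{{\rm rk}_k\sG}}{|W_\sG|}\sum_{w\in W_\sG\sigma}\frac{\langle\xi,R^\sG_w\rangle}{\det(1-xw)},
\end{equation}
the determinant being taken on the cocharacters of a maximal torus. This is the degree polynomial of $\xi$ divided by the polynomial giving $|\sG(k)|_{p'}$ \cite[\S7]{DL}.

For functions of a real variable $x>1$, the notation $f\doteq g$ means that $f=cx^ag$ for some real numbers $c\ne0$ and $a$.

\section{Review of the two correspondences}\label{review}

By \cite[Thm.~I.9.6]{FS}, the map $\pi\mapsto\FS_\pi$ is compatible with the correspondence for tori, twisting by characters, products, restriction of scalars, and parabolic induction. It is also compatible with pull-back along a homomorphism $\eta$ inducing an isomorphism of adjoint groups. We use the following parts of \cite[Thm.~1]{So}.

\begin{enumerate}
\item[(L1)] The map $\sL$ has the same compatibilities, twists being weakly unramified. For $\eta$ as above, the packet of ${}^L\eta\circ\phi$ consists exactly of the constituents of the $\eta^*\pi$ with $\pi\in\Pi_\phi$.
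\item[(L2)] The representation $\pi$ is tempered, resp.~essentially square-integrable, if and only if $\phi_\pi$ is bounded, resp.~discrete.
\item[(L3)] The Hiraga--Ichino--Ikeda formula holds. If $\tau$ is a unipotent discrete series of a Levi subgroup $M$, the Plancherel density at $i_P^G(\tau)$ is
$$
c\,\dim(\rho_\tau)\,|\gamma(0,{\rm Ad}\circ\phi_\tau,\psi)|.
$$
Here ${\rm Ad}$ acts on $\Lie\widehat G/\Lie Z(\widehat M)^\Gamma$, and $c>0$ depends only on $\phi_\tau$ up to unramified twist.
\end{enumerate}
In (L1), compatibility with induction follows from compatibility with cuspidal supports, since the cuspidal support map of \cite{AMS} preserves $s_\phi$.

We call $s_\phi$ \emph{discrete} if $\phi$ is discrete. A bounded $\phi$ is determined by $s_\phi$. Indeed, the polar decomposition of $s_\phi$ gives $\phi(\Phi)$ and the neutral element of an $\mathfrak{sl}_2$-triple in its centralizer, and the neutral element determines the triple up to conjugacy.

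For $x=q^\epsilon$, consider the automorphism $z\mapsto z_x=z|z|^{\epsilon-1}$ of $\C^\times$. Put $[z]=|1-z|\,|z|^{-1/2}$ for $z\neq1$, and $[1]=1$. For $s\in\cS(G)$ define
$$
\gamma^G_s(x)=\prod_z\frac{[z_x]}{[x^{-1}z_x]},
$$
where $z$ runs over the eigenvalues of $s$ on $\Lie\widehat G^{I_F}$, with multiplicity. Suppose $G$ is semisimple and $s=s_\phi$ is discrete. Up to sign and a fixed power of $x$, this is then the adjoint $\gamma$-factor of $\phi$ with $q$ replaced by $x$. It is a rational function of $x^{1/2}$, invariant up to sign under $x\mapsto x^{-1}$. Hence for two discrete points, $\gamma^G_s\doteq\gamma^G_{s'}$ means that the ratio is constant. The last result we need is the following.

\begin{enumerate}
\item[(L4)] Let $G$ be absolutely simple, and let $\pi$ be a supercuspidal representation containing the cuspidal unipotent representation $\xi$ of a parahoric subgroup. Then $\delta_\xi\doteq\gamma^G_{\sL(\pi)}$. If $s$ is discrete and $\delta_\xi\doteq\gamma^G_s$, then $s$ and $\sL(\pi)$ have the same image in $\cS(G_{\rm sc})$.
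\end{enumerate}
When $G$ splits over $L$ this is \cite[Thm.~1]{FOS}. For ramified $G$, the correspondence is defined in \cite{So} by transport from an $L$-split companion group with dual group $\widehat G^{I_F}$. The transport changes neither $\delta_\xi$ nor $\gamma_s$, so (L4) holds in that case too.

\section{Stable averaging on the elliptic set}\label{averaging}

In \S\S\ref{averaging}--\ref{fdsec} the group $G$ is semisimple. Its pure inner forms $G_b$ are indexed by the finite set $H^1(F,G)=B(G)_{\rm bas}$, and $G_b(F)$ is the centralizer of $b\sigma$ in $G(L)$.

Let $\cC$ be the disjoint union over $b$ of the sets of strongly regular elliptic conjugacy classes in $G_b(F)$. A point of $\cC$ is the $G(L)$-conjugacy class of a commuting pair $(b\sigma,g)$. The centralizer $T_g$ of $g$ is an anisotropic $F$-torus. The stable class of the point consists of the pairs $(tb\sigma,g)$ with $t\in T_g(L)$. It is a torsor under the finite group
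$$
A_g=H^1(F,T_g)=B(T_g)=X_*(T_g)_\Gamma.
$$
It meets every $G_b(F)$, since $A_g\to\pi_1(G)_\Gamma=H^1(F,G)$ is onto. Let $\Av$ be the operator which averages a function on $\cC$ over stable classes. We call $f$ \emph{stable} if $\Av f=f$.

We give functions on $\cC$ the sum of the usual elliptic inner products, with all anisotropic tori of volume one. Then $\Av$ is an orthogonal projection. Let $\cR$ be the group generated by the restrictions to $\cC$ of the irreducible characters $\Theta_\pi$ of the groups $G_b(F)$, and let $\cR_\C$ be its complex span. We recall some standard facts.

\begin{enumerate}
\item[(E1)] On $\cC$, each $\Theta_\pi$ is an integral combination of irreducible tempered characters with the same supercuspidal support. This follows from the Langlands classification.
\item[(E2)] Group the irreducible tempered representations according to the discrete series of a Levi subgroup from which they are induced. Different groups are orthogonal, and the discrete series are orthonormal. The size of a group and the norms of its members are bounded in terms of the root system \cite[\S6]{Ar93}.
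\item[(E3)] The inner product is integral on $\cR$ \cite[III.4]{SS}.
\item[(E4)] Suppose a test function has trace zero on all properly induced representations. Then its non-elliptic regular orbital integrals vanish \cite{Ka}, and its elliptic orbital integrals define an element of $\cR_\C$ \cite[Thm.~5.1]{Ar93}.
\item[(E5)] A combination of discrete series characters which is stably invariant on the elliptic set is a stable distribution \cite[Thms.~6.1, 6.2]{Ar96}.
\end{enumerate}

Let $\cR_\varphi\subset\cR$ be generated by the $\Theta_\pi$ with $\FS_\pi=\varphi$. By (E1) and (E2), $\cR_\C$ is the orthogonal sum of the spans of the $\cR_\varphi$. Write ${\rm pr}_\varphi$ for the projections. The next statement is a variant of the arguments of \cite{Fu25,Han}. We will need its uniform denominator.

\begin{prop}\label{avprop}
There is an integer $N\neq0$, depending only on the root datum of $G_{\overline F}$, such that $N\Av(\cR_\varphi)\subset\cR_\varphi$ for all $\varphi$. In particular, ${\rm pr}_\varphi$ preserves stable functions.
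\end{prop}

\begin{proof}
For a representation $V$ of $\widehat G$ and a point $c=(b\sigma,g)$, put
$$
(T_Vf)(c)=\sum_{\lambda\in X_*(T_g)}\dim V[\lambda]\;f(\lambda\cdot c).
$$
Suppose $V$ is irreducible. By \cite[Thm.~6.5.2]{HKW}, up to a sign and the replacement of $V$ by its dual, $T_V\Theta_\pi$ is the character on $\cC$ of the finite-length virtual representation obtained from $\pi$ by the Hecke operator of $V$. Hecke operators commute with excursion operators \cite[Ch.~IX]{FS}, so all its constituents have parameter $\FS_\pi$. Thus every $T_V$ preserves $\cR_\varphi$.

A character $\kappa$ of $A_g$ is an element of a maximal torus of $\widehat G$. Its order divides the order $e$ of the automorphism group of the root system. On the $\kappa$-eigenfunctions on a stable class, $T_V$ acts by ${\rm tr}(\kappa|V)$. Take $V$ faithful. Let $Q\in\Z[X]$ have as its roots all sums of $\dim V$ $e$-th roots of unity, except $\dim V$ itself. Then $Q(T_V)=Q(\dim V)\Av$, and we take $N=Q(\dim V)$.
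\end{proof}

\section{Stability of Deligne--Lusztig functions}\label{DLsec}

Let $S$ be a maximal $L$-split torus which is defined over $F$ and contains a maximal $F$-split torus. Let $r=\dim S$, let $T={\rm Cent}_G(S)$, and let $\cA$ be the apartment of $S$ over $L$. The Iwahori--Weyl group $\widetilde W=W_a\rtimes\Omega$ is an extension of the finite Weyl group $W$ by $\Lambda=X_*(T)_{I_F}$.

For $y\in\widetilde W\sigma$, write $\bar y$ for its image in $W\sigma$. Call $y$ and $\bar y$ \emph{elliptic} if $1$ is not an eigenvalue of $\bar y$ on $X_*(S)_{\mathbb R}$. Then $y$ has a unique fixed point in $\cA$. Choose a lift $\dot y=b\sigma$ with $b\in N_G(S)(L)$. The fixed point is a vertex of the building of $G_b(F)$. Let $K_y$ be its parahoric subgroup, with reductive quotient $\sG_y$. The tori $S$ and $T$ are anisotropic $F$-tori of $G_b$, and $S$ reduces to a maximal torus $\sS_y\subset\sG_y$. These rational structures on the tori depend only on $\bar y$, and
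$$
A_y:=\Lambda/(1-\bar y)\Lambda=B(T).
$$

Let $\theta$ be a character of $\sS_y(k)$. Inflate $R_{\sS_y}^{\sG_y}(\theta)$ to $K_y$ and extend it by zero to a function $\dot R_\theta$ on $G_b(F)$. For strongly regular elliptic $g\in G_b(F)$ define the finite sum
$$
R_{y,\theta}(g)=\sum_{h\in G_b(F)/K_y}\dot R_\theta(h^{-1}gh),
$$
and let $R_{y,\theta}$ vanish on the other pure inner forms. The function $R_y:=R_{y,1}$ depends only on the $\widetilde W$-conjugacy class of $y$.

The $K_y^+$-invariants of a properly induced representation are a sum of representations Harish-Chandra induced from proper Levi subgroups of $\sG_y$. These are orthogonal to $R_{\sS_y}^{\sG_y}(\theta)$. So (E4) and the Weyl integration formula give $R_{y,\theta}\in\cR_\C$ and
\begin{equation}\label{pairing}
\langle\Theta_\pi,R_{y,\theta}\rangle=\big\langle\pi^{K_y^+},R_{\sS_y}^{\sG_y}(\theta)\big\rangle
\end{equation}
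for representations $\pi$ of $G_b(F)$.

\begin{theorem}\label{DLthm}
For every elliptic $y$ we have $\Av R_y=|A_y|^{-1}\sum_{\lambda\in A_y}R_{\lambda y}$.
\end{theorem}

For $L$-split groups, and under restrictions on $p$, results of this kind are due to DeBacker--Reeder \cite{DR} and Kazhdan--Varshavsky \cite{KV}. We first prove the identity for large residue fields by evaluating on very regular elements, in the spirit of Henniart \cite{He}. We then descend by a congruence. Base change of large prime degree is used for related purposes in \cite{Co,CF}.

\begin{lemma}\label{fewtheta}
If $\pi$ is irreducible, then \eqref{pairing} is nonzero for at most $|W|$ characters $\theta$.
\end{lemma}

\begin{proof}
For such a $\theta$, some constituent of $\pi^{K_y^+}$ lies in the geometric series of $(\sS_y,\theta)$. Its cuspidal support is a depth-zero minimal $K$-type of $\pi$. After conjugation, its parahoric subgroup contains a fixed Iwahori subgroup. Any two such types in $\pi$ are associate \cite{MP}. By the Bruhat decomposition, the association is realized by an element normalizing a fixed maximal $L$-split torus. Geometric series are indexed by orbits in $X^*(S)\otimes\mathbb Q/\Z$ under subgroups of $W$ \cite[\S5]{DL}, compatibly with Harish-Chandra induction. Hence all the $\theta$ in question lie in one $W$-orbit.
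\end{proof}

The same argument shows that if $\pi$ is unipotent, then every constituent of every $\pi^{K^+}$ is unipotent. The next lemma is known (compare \cite{Di,Co}); we include a short proof.

\begin{lemma}\label{cong}
Let $\sS$ be a maximal torus of a connected reductive $k$-group $\sG$, and let $n$ be a prime not dividing $p\,|\sG(k)|$. On $\sG(k)$, the characters $R_\sS^\sG(1)$ formed over $k$ and over $k_n$ are congruent modulo $n$.
\end{lemma}

\begin{proof}
Let $X$ and $X'$ be the Deligne--Lusztig varieties of $\sS\subset\sG$ and of ${\rm Res}_{k_n/k}\sS\subset{\rm Res}_{k_n/k}\sG$, formed with Borel subgroups $\mathsf B$ and $\mathsf B^n$ over $\bar k$. The cyclic shift $\zeta$ acts on $X'$, commutes with $\sG(k)$, and has fixed locus $X$. Let $g=g_sg_u\in\sG(k)$. By the fixed point formula \cite[Thm.~3.2]{DL}, the Lefschetz numbers satisfy
$$
\mathcal L(g,X')\equiv\mathcal L(g\zeta,X')=\mathcal L(g_u,X'^{\,g_s\zeta})=\mathcal L(g_u,X^{g_s})=\mathcal L(g,X).\qedhere
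$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{DLthm}]
Let $n$ be a large prime. Then $\bar y$ and $\bar y^n$ generate the same group of automorphisms of $\Lambda$. So $y^n$ is elliptic for $G_{F_n}$ and $A_{y^n}=A_y$. Moreover $(\lambda y)^n=\lambda'y^n$, where $\lambda'=n\lambda$ in $A_y$.

\smallskip
\noindent{\bf Step 1: the identity holds for $(F_n,y^n)$ when $n$ is large.} In this step we write $F,k,y$ for $F_n,k_n,y^n$, and ``bounded'' means bounded independently of $n$.

Lift each $t\in\sS_y(k)$ to the element of $S(F)$ of order prime to $p$. Call $t$ \emph{good} if this lift is strongly regular in $G$. No nontrivial element of the absolute Weyl group fixes $S$ pointwise. So the elements which are not good lie in a fixed proper closed subvariety of $\sS_y$, and their proportion tends to $0$ as $n$ grows.

Let $t$ be good. The centralizer $T^+$ of $t$ in $K_y^+$ is the pro-unipotent radical of the parahoric subgroup of $T(F)$, so it depends only on $\bar y$. Since $t$ has order prime to $p$ and $K_y^+$ is a pro-$p$ group, the map
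$$
K_y^+\times T^+\to tK_y^+,\qquad(h,u)\mapsto htuh^{-1},
$$
is onto and preserves normalized Haar measures. (In a finite quotient of $K_y^+$ all its fibers have the same size.) Also $t$ is regular in $\sG_y$. So \eqref{pairing} and \cite[7.6.2]{DL} give, for every $f\in\cR$,
\begin{equation}\label{fourier}
\sum_\theta\langle f,R_{y,\theta}\rangle\,\theta(t)=\int_{T^+}f(\dot y,tu)\,du.
\end{equation}
Indeed, for $f=\Theta_\pi$ both sides are the trace of $t$ on $\pi^{K_y^+}$.

Fix an irreducible tempered representation $\pi$ of a pure inner form, and put
$$
a(\theta)=\langle\Av\Theta_\pi,R_{y,\theta}\rangle-|A_y|^{-1}\sum_{\lambda\in A_y}\langle\Theta_\pi,R_{\lambda y,\theta}\rangle.
$$
The pairs $(\dot\lambda\dot y,tu)$, $\lambda\in A_y$, form a stable class. Hence by \eqref{fourier} the Fourier transform $\hat a$ vanishes at all good $t$.

On the other hand, $N\Av\Theta_\pi$ lies in $\cR$ by Proposition \ref{avprop}, and it has bounded norm. Express it in irreducible tempered characters and group them as in (E2). By (E3), each group whose contribution is nonzero on $\cC$ adds at least $1$ to the squared norm. Thus $\Av\Theta_\pi$ is a combination of a bounded number of irreducible characters. By Lemma \ref{fewtheta}, the support of $a$ is bounded.

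A nonzero function satisfies $|{\rm supp}\,a|\cdot|{\rm supp}\,\hat a|\ge|\sS_y(k)|$. Therefore $a=0$ once $n$ exceeds a bound independent of $\pi$. Taking $\theta=1$, we find that the difference of the two sides of the theorem is orthogonal to all tempered characters. It lies in $\cR_\C$, so it is zero.

\smallskip
\noindent{\bf Step 2: descent to $F$.} Fix $c=(b\sigma,g)\in\cC$. For large primes $n$, the torus $T_g$ remains anisotropic over $F_n$, and restriction $H^1(F,T_g)\to H^1(F_n,T_g)$ is bijective. So $c\mapsto c_n=((b\sigma)^n,g)$ identifies the stable class of $c$ with that of $c_n$. We claim that
\begin{equation}\label{congR}
R_{y^n}(c_n)\equiv R_y(c)\pmod n.
\end{equation}
The left side is the sum of the values at $h^{-1}gh$ of the inflated character, where $h$ runs over $Y_n/K_{y^n}$ and
$$
Y_n=\{h\in G(L):h^{-1}(b\sigma)^nh=\dot y^n\}.
$$
The map $h\mapsto b\sigma\,h\,\dot y^{-1}$ induces an action of $\Z/n\Z$ on $Y_n/K_{y^n}$ which preserves the summands. By Lang's theorem for the parahoric group scheme, its fixed set is $Y_1/K_y$. So \eqref{congR} follows from Lemma \ref{cong}.

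Apply \eqref{congR} to all $\lambda y$ and all stable conjugates of $c$. Together with Step 1, it shows that the two rational numbers $(\Av R_y)(c)$ and $|A_y|^{-1}\sum_\lambda R_{\lambda y}(c)$ are congruent modulo all large primes. Hence they are equal.
\end{proof}

\section{Formal degrees as stable functions}\label{fdsec}

For a unipotent representation $\pi$ of $G_b(F)$, define the rational function
\begin{equation}\label{dpi}
d_\pi(x)=\frac1{|\Omega^\sigma|}\sum_\cF(-1)^{\dim\cF}\,\delta_{\pi^{K_\cF^+}}(x).
\end{equation}
Here $\cF$ runs over the facets of a closed alcove in the building of $G_b(F)$. Normalize Haar measure so that each parahoric subgroup $K$ has volume $|K/K^+|_{p'}$. Then $d_\pi(q)$ is the value at $1$ of the Euler--Poincar\'e function of $\pi$ \cite[III.4]{SS}. By the Plancherel formula, it is the formal degree of $\pi$ if $\pi$ is a discrete series, and it is $0$ for other irreducible tempered $\pi$.

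Put $\epsilon_\pi=(-1)^{{\rm rk}_FG_b}$. For $x>1$ define
$$
f_x=\sum_{y}\frac{R_y}{|Z_{\widetilde W}(y)|\,\det(1-x\bar y)}\in\cR_\C,
$$
where $y$ runs over the elliptic $\widetilde W$-classes in $\widetilde W\sigma$. Part (b) below is a form of the expression of formal degrees by elliptic fake degrees in \cite{CO}.

\begin{prop}\label{fx}
\begin{enumerate}
\item[(a)] The function $f_x$ is stable.
\item[(b)] If $\pi$ is unipotent, then $\langle\Theta_\pi,f_x\rangle=\epsilon_\pi d_\pi(x)$. In particular $d_\pi(x^{-1})=x^rd_\pi(x)$.
\item[(c)] The function $f_x$ is a combination of unipotent tempered characters, and $f_q=\sum\epsilon_\pi d_\pi(q)\Theta_\pi$, summed over the unipotent discrete series of all the $G_b(F)$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) The terms with a given $W$-class of $\bar y$ add up to
$$
\frac{1}{|Z_W(\bar y)|\,|\Lambda^{\bar y}|\,\det(1-x\bar y)}\sum_{\lambda\in A_y}R_{\lambda y}.
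$$
This is stable by Theorem \ref{DLthm}.

(b) Represent $b\sigma$ by an element $\sigma_b\in\Omega\sigma$. Inserting \eqref{delta} in \eqref{dpi} gives
$$
\epsilon_\pi d_\pi(x)=\frac1{|\Omega^\sigma|}\sum_{(y,\cF)}\frac{(-1)^{\dim\cF^y}}{|{\rm Stab}_{W_a}(y,\cF)|}\cdot\frac{m(y,\cF)}{\det(1-x\bar y)}.
$$
Here $(y,\cF)$ runs over the $W_a$-classes of pairs with $y\in W_a\sigma_b$ and $\cF$ a $y$-stable facet of $\cA$. After $\cF$ is moved into the base alcove, $m(y,\cF)$ is the inner product of $\pi^{K_\cF^+}$ with the Deligne--Lusztig character of type $y$.

By transitivity of Harish-Chandra restriction, $m(y,\cF)$ does not change when $\cF$ is replaced by a $y$-stable facet in its closure. As $\cA^y$ is connected, $m(y,\cF)$ depends only on $y$. The remaining sum over $\cF$ is the orbifold Euler characteristic of $\cA^y/Z_{W_a}(y)$. This orbifold is finitely covered by a compact torus of dimension $\dim\cA^y$. So the sum is $0$ unless $y$ is elliptic, and then it is $|Z_{W_a}(y)|^{-1}$.

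The stabilizer of $W_a\sigma_b$ in $\widetilde W$ is $W_a\Omega^\sigma$, so passing to $\widetilde W$-classes absorbs the factor $|\Omega^\sigma|^{-1}$. Now apply \eqref{pairing}. The functional equation holds because $\det(1-x\bar y)$ is palindromic of degree $r$ for elliptic $y$.

(c) By (E1) and (E2), unipotent and non-unipotent characters span orthogonal subspaces of $\cR_\C$. By \eqref{pairing}, $f_x$ is orthogonal to the second. The two sides of the last formula have the same inner product with every irreducible tempered character.
\end{proof}

\section{Formal degrees: non-supercuspidal case}\label{heckesec}

Let $G$ be absolutely simple and simply connected. Fix a unipotent Bernstein component $[M,\tau]$ with $M\ne G$, and let $(K,\xi)$ be its cuspidal unipotent type. We recall the structure of its Hecke algebra $\mathcal H$ from \cite[\S1]{Lu95}, \cite{Mo} and \cite[\S3]{So}.

It is the Iwahori--Hecke algebra of an affine Coxeter group $X\rtimes W_0$, and all its parameters are positive powers of $q$. Here $X$ is the root lattice of a reduced root system $\Sigma$, whose rank $m$ is the split rank of $Z(M)$. The torus ${\rm Hom}(X,\C^\times)$ parametrizes the isomorphism classes $\tau_t$ of unramified twists of $\tau$. Supercuspidal supports correspond to central characters of $\mathcal H$-modules. Discrete series and Plancherel measures also correspond \cite{BHK}.

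By \cite{Op04}, the Plancherel density on the unitary $\tau_t$ is a constant multiple of
$$
\mu(t)=\prod_{\alpha\in\Sigma}\frac{1-\alpha(t)^2}{(1-a_\alpha^{-1}\alpha(t))(1+b_\alpha^{-1}\alpha(t))}.
$$
Here $a_\alpha=(q_\alpha q'_\alpha)^{1/2}$ and $b_\alpha=(q_\alpha/q'_\alpha)^{1/2}$, where $q_\alpha,q'_\alpha>1$ are the parameters of two consecutive walls orthogonal to $\alpha$. In particular
\begin{equation}\label{ab}
a_\alpha^{-1}<b_\alpha<a_\alpha.
\end{equation}
The Steinberg module of $\mathcal H$ is a discrete series. Its central character is represented by the point $t_{\rm St}$ with $\alpha(t_{\rm St})=a_\alpha$ for all simple $\alpha$.

Put $s_t=\sL(\tau_t)\in\cS(M)$ and $V=\Lie\widehat G^{I_F}/\Lie\widehat M^{I_F}$.

\begin{lemma}\label{mu}
There is a constant $c\neq0$ such that, as rational functions of $t$,
$$
\mu(t)=c\,\frac{\det(1-s_t\,|\,V)}{\det(1-q^{-1}s_t\,|\,V)}.
$$
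\end{lemma}

\begin{proof}
A $\gamma$-factor depends only on the semisimplified parameter. For unitary $t$, the $\varepsilon$-factor has constant absolute value, and the contribution of $\Lie\widehat M$ is constant. So for such $t$, (L3) gives the identity between absolute values.

Both sides are real for unitary $t$. For the right side, the Weyl element of ${\rm SL}_2$ shows that the complex conjugates of the eigenvalues of $s_t$ are the eigenvalues of $s_t^{-1}$, and $V$ is self-dual. So the squares of the two sides agree on a Zariski dense set.
\end{proof}

Fix a generic cocharacter $\nu$ of $Z(\widehat M)^{\Gamma,\circ}$. Along a curve $u\mapsto t\nu(u)$, both sides of Lemma \ref{mu} are, up to constants, products of factors $(1-zu^j)^{\pm1}$ with $j\neq0$.

\begin{lemma}\label{rigid}
Suppose that $|t|=|t_{\rm St}|$ and that the image of $s_t$ in $\cS(G)$ is discrete. Then $t=t_{\rm St}$.
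\end{lemma}

\begin{proof}
Consider a discrete parameter $\phi$ of a reductive group $H$. By $\mathfrak{sl}_2$-theory, the multiplicity of the eigenvalue $1$ of $s_\phi$ on $\Lie\widehat H^{I_F}$ exceeds that of $q$ by the dimension of the centralizer of $\phi$. This dimension is the split rank of $Z(H)$. Apply this to $G$ and to $M$. By Lemma \ref{mu}, the function $\mu(t\nu(u))$ has a pole of order $m$ at $u=1$.

The support of a positive root $\alpha$ contains a simple root conjugate to $\alpha$. Hence $|\alpha(t)|\ge a_\alpha$, with equality only if $\alpha$ is simple. In view of \eqref{ab}, the only denominators of $\mu$ which can vanish at $t$ are the $m$ factors $1-a_\alpha^{-1}\alpha(t)$ with $\alpha$ simple. So all of these vanish. As the simple roots generate $X$, we get $t=t_{\rm St}$.
\end{proof}

The next statement is the version of (L3) with variable $q$, and is essentially contained in \cite{Re,Op16}. We derive the form we need.

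\begin{prop}\label{generic}
Let $G$ be absolutely simple, and either simply connected or adjoint. If $\pi$ is a unipotent discrete series which is not supercuspidal, then $x^{r/2}d_\pi(x)/\gamma^G_{\sL(\pi)}(x)$ is a positive constant.
\end{prop}

\begin{proof}
Suppose first that $G$ is simply connected. Let $E$ be the $\mathcal H$-module of $\pi$, with central character $t$. Define $\mathcal H_x$ and $\mu_x$ by replacing $q$ by $x$, and define $t_x$ by applying $z\mapsto z_x$ to $t$. By \cite[\S5]{Op04} and \cite{OS}, $E$ belongs to a continuous family of discrete series $E_x$ of $\mathcal H_x$ with central characters $t_x$, and
$$
{\rm fdeg}(E_x)\doteq|\mu'_x(t_x)|.
$$
The prime means that vanishing factors are omitted.

The finite parahoric subalgebras of $\mathcal H_x$ are semisimple. So the multiplicities in the restrictions of $E_x$ to them do not depend on $x$. They are the multiplicities of the constituents of the $\pi^{K^+_\cF}$. For such a constituent, $\delta$ is $\delta_\xi$ divided by the corresponding Schur element. Thus the Euler--Poincar\'e formula for ${\rm fdeg}(E_x)$ \cite{Re,OS} is, term by term, the sum \eqref{dpi} divided by $\delta_\xi(x)$. This gives
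$$
d_\pi(x)\doteq\delta_\xi(x)\,|\mu_x'(t_x)|.
$$

Next, $\delta_\xi\doteq\gamma^M_{s_t}$. Indeed, both sides factor over $Z(M)^\circ$ and the simple factors of $M_{\rm ad}$. The torus contributes $\det(x-\Phi\,|\,X_*(Z(M)^\circ)^{I_F})^{-1}$ to each side. For the simple factors we use (L4), noting that a restriction of scalars of residue degree $f$ replaces $x$ by $x^f$ on both sides.

Finally, restrict Lemma \ref{mu} to the curve $t\nu(u)$, and replace every factor $1-zu^j$ by $1-z_xu^j$. This applies the automorphism $z\mapsto z_x$ to the divisors of both sides on $\C^\times$. So the two new functions differ by a monomial $c(x)u^i$. Comparing leading terms at $u=0$ shows that $|c(x)|\doteq1$. Comparing them at $u=1$ then gives $|\mu'_x(t_x)|\doteq\gamma^G_{s_t}(x)/\gamma^M_{s_t}(x)$.

Altogether $d_\pi\doteq\gamma^G_{\sL(\pi)}$. The functional equation in Proposition \ref{fx}(b) determines the power of $x$, and evaluation at $q$ determines the sign.

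Now let $G$ be adjoint. We claim that $\pi$ has the same invariants under $K_\cF^+$ as under the corresponding subgroup $K^+_{\cF,{\rm sc}}$ of $G_{\rm sc}(F)$. Indeed, $\pi$ is spanned by the spaces $\pi^{K^+_{\cF'}}$, for $\cF'$ in the building. Using an apartment containing $\cF$ and $\cF'$, we see that $K_\cF^+$ is the product of the image of $K^+_{\cF,{\rm sc}}$ with $K_\cF^+\cap K_{\cF'}^+$. So the two averaging operators agree on each $\pi^{K^+_{\cF'}}$, which proves the claim. Hence $|\Omega^\sigma|\,d_\pi$ is the sum of the $d_{\pi'}$ over the constituents $\pi'$ of the pull-back of $\pi$ to $G_{\rm sc}(F)$. We conclude by (L1).
\end{proof}

\section{Stable combinations of supercuspidal characters}\label{cuspsec}

\begin{prop}\label{key}
Let $G\neq1$ be semisimple and quasi-split. Let $f$ be a linear combination of characters of unipotent supercuspidal representations of the groups $G_b(F)$. If $f$ is stable, then $\langle f,R_y\rangle=0$ for every elliptic $y$. In particular $\langle f,f_x\rangle=0$ for all $x$.
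\end{prop}

\begin{proof}
By Theorem \ref{DLthm}, the number $\langle f,R_y\rangle=\langle f,\Av R_y\rangle$ depends only on $\bar y$. Call it $m(\bar y)$. For a unipotent supercuspidal $\pi$, every $\pi^{K^+}$ is a sum of cuspidal unipotent representations \cite{MP}. So \eqref{pairing} gives the following property.
\begin{enumerate}
\item[($*$)] For each vertex $v$ of the building of $G(F)$ there is a combination $\xi_v$ of cuspidal unipotent characters such that $m(\bar y)=\langle\xi_v,R^{\sG_y}_{\sS_y}(1)\rangle$ for all elliptic $y\in W_a\sigma$ belonging to $v$.
\end{enumerate}
We show that any function $m$ with this property is zero. The property concerns only the pair $(W_a,\sigma)$. It passes to one $F$-simple factor when the components of $y$ in the others are fixed, and it is insensitive to restriction of scalars. So we may assume that $W_a$ is irreducible.

As $G$ is quasi-split, $\sigma$ fixes a special vertex of the base alcove of $\cA$, which we take as origin. Then $W_a=Q^\vee\rtimes W$, where $Q^\vee$ is the coroot lattice of a reduced root system. Let $P^\vee$ be its coweight lattice. Let $\sG$ be the reductive quotient at the origin, and put $\xi=\xi_0$. Then $\langle\xi,R_w^\sG\rangle$ equals $m(w)$ for elliptic $w\in W\sigma$, and it vanishes for other $w$ because $\xi$ is cuspidal. By ($*$), we have $m(w)=0$ whenever $w$ has a lift $y\in W_a\sigma$ such that $\sG_y$ has no cuspidal unipotent character. The facts on unipotent characters used below are in \cite[\S\S13.7--13.9]{Ca}.

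\smallskip
\noindent{\bf Classical types.} Here $\sG(k)$ has at most one cuspidal unipotent character $\xi^0$, and we may assume it exists. We claim that $\delta_{\xi^0}$ has a pole of order $r$ at $x=-1$.

In type ${}^2A_r$, the order polynomial vanishes to order $r$ at $-1$, while the degree polynomial takes, up to sign, the value of a character degree of the symmetric group. In the other types
$$
\delta_{\xi^0}(x)\doteq\prod_{h=1}^{l}(x^h+1)^{-(l+1-h)}.
$$
Here $(r,l)=(j^2+j,2j)$ in types $B$ and $C$, and $(r,l)=(j^2,2j-1)$ in types $D$ and ${}^2D$. The numbers $l+1-h$ with $h$ odd add up to $r$, which proves the claim.

In \eqref{delta}, only $w=-1$ can produce such a pole. So $-1\in W\sigma$ and $\langle\xi^0,R^\sG_{-1}\rangle\neq0$. Let $\beta$ be the highest root. The lift $y=\beta^\vee\cdot(-1)$ has fixed point $\beta^\vee/2$. The roots which are integral at this point are $\pm\beta$ and the roots orthogonal to $\beta$. So $\sG_y$ has a factor of type $A_1$, and it has no cuspidal unipotent character. Thus $m(-1)=0$. Since $\xi$ is a multiple of $\xi^0$, we get $\xi=0$.

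\smallskip
\noindent{\bf Exceptional types.} At a vertex which is not special in $\cA$, the affine Dynkin diagram shows that the reductive quotient has a factor of untwisted type $A$ over an extension of $k$, or else has type $B_4$, $D_8$ or ${}^2D_5$. None of these groups has a cuspidal unipotent character.

So if $m(w)\neq0$, every lift of $w$ has its fixed point in $P^\vee$. This means that $(1-w)^{-1}Q^\vee/Q^\vee\subset(P^\vee/Q^\vee)^\sigma$. Hence $\det(1-w)$ divides $3$ in type $E_6$, divides $2$ in type $E_7$, and equals $1$ in the other types.

The elliptic classes satisfying this condition are determined by their characteristic polynomials (see \cite[App.~B]{GP}). They are listed below, with $\Psi_d$ the $d$-th cyclotomic polynomial. The integer $a$ is the order of vanishing at $0$ of the degree polynomials of the cuspidal unipotent characters of $\sG$. If $D$ is the least common multiple of the polynomials in a row, then $e=\deg D-r$.
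$$
\begin{array}{c|l|c|c}
\text{type}&\det(1-xw)&a&e\\ \hline
G_2&\Psi_6&1&0\\
{}^3D_4&\Psi_{12},\ \Psi_6^2&3&4\\
F_4&\Psi_{12},\ \Psi_6^2&4&4\\
E_6&\Psi_3\Psi_{12},\ \Psi_9,\ \Psi_3\Psi_6^2&7&10\\
{}^2E_6&\Psi_6\Psi_{12},\ \Psi_{18},\ \Psi_6^3&7&10\\
E_7&\Psi_2\Psi_{18},\ \Psi_2\Psi_{14},\ \Psi_2\Psi_6\Psi_{12},\ \Psi_2\Psi_6\Psi_{10},\ \Psi_2\Psi_6^3&11&20\\
E_8&\text{the nine polynomials in the next table}&16&54
\end{array}
$$
By \eqref{delta} applied to $\xi$, we have
\begin{equation}\label{vanish}
\sum_w\frac{m(w)}{|Z_W(w)|\,\det(1-xw)}\equiv0\pmod{x^a},
\end{equation}
where $w$ runs over the listed classes.

The left side is $U/D$ for a polynomial $U$ with $U(x)=x^eU(x^{-1})$. Outside type $E_8$ we have $e<2a$, so \eqref{vanish} forces $U=0$. In each row the functions $\det(1-xw)^{-1}$ are linearly independent, as one sees from their poles. Hence $m=0$.

In type $E_8$, the coefficients of $x^i$ in $\det(1-xw)^{-1}$ are as follows.
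$$
\begin{array}{c|rrrrrrrrr}
i&0&4&5&7&8&9&10&11&13\\ \hline
\Psi_{30}&1&0&1&1&0&0&0&0&0\\
\Psi_{15}&1&0&-1&-1&0&0&0&0&0\\
\Psi_{24}&1&1&0&0&0&0&0&0&0\\
\Psi_{20}&1&0&0&0&0&0&-1&0&0\\
\Psi_{12}^2&1&1&0&0&-4&0&-2&0&0\\
\Psi_6\Psi_{18}&1&0&0&0&0&-1&-1&0&0\\
\Psi_{10}^2&1&0&-2&-2&0&0&3&6&0\\
\Psi_6^2\Psi_{12}&1&-3&-4&2&4&2&-2&-4&4\\
\Psi_6^4&1&-15&-24&36&60&20&-70&-120&120
\end{array}
$$
The rows are linearly independent. In a linear relation, column $13$ and the difference of columns $7$ and $5$ eliminate the last two rows. Columns $11,9,8,10,4$ then eliminate one row each, going upwards. Columns $0$ and $5$ eliminate the first two rows. So \eqref{vanish} again gives $m=0$.
\end{proof}

\section{Construction of parameters: discrete series}\label{discsec}

\begin{prop}\label{disc}
Let $G$ be adjoint, with quasi-split inner form $G^*$. For every unipotent discrete series $\pi$ of $G(F)$ there is an Iwahori-spherical discrete series $\pi^*$ of $G^*(F)$ with $\FS_\pi=\FS_{\pi^*}$. Consequently $\FS_\pi$ is unramified and is a discrete point of $\cS(G)$.
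\end{prop}

\begin{proof}
The group $G$ is a pure inner form of $G^*$. Put $\varphi=\FS_\pi$. By Propositions \ref{avprop} and \ref{fx}, the function ${\rm pr}_\varphi f_q$ is stable and nonzero. Every stable class meets $G^*(F)$, so its restriction to $G^*(F)$ is nonzero. Up to sign this restriction is
$$
\Theta=\sum d_{\pi'}(q)\,\Theta_{\pi'},
$$
summed over the unipotent discrete series $\pi'$ of $G^*(F)$ with $\FS_{\pi'}=\varphi$. The coefficients are positive, and $\Theta$ is a stable distribution by (E5).

Choose a standard parabolic subgroup $P\subseteq G^*$ which is minimal among those for which some $\pi'$ has a nonzero Jacquet module. Let $M$ be its Levi factor. The Jacquet module of $\Theta$ is a nonempty combination of unipotent supercuspidal characters of $M(F)$, with positive coefficients. It is stable, because Jacquet functors preserve stability by Casselman's character formula \cite[Lemma~2.3]{Hi}.

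Its pull-back $f$ to $M_{\rm sc}(F)$ has the same properties. Since $H^1(F,M_{\rm sc})$ is trivial, $f$ is stable in the sense of \S\ref{averaging}. By positivity and Proposition \ref{fx}(c), $f$ is not orthogonal to the function $f_q$ of $M_{\rm sc}$. Proposition \ref{key} now forces $M_{\rm sc}=1$.

So $M$ is a torus, and some $\pi'=\pi^*$ is Iwahori-spherical. Both correspondences are compatible with tori and with induction, so $\FS_{\pi^*}=\sL(\pi^*)$. This point is discrete by (L2).
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{stab}}\label{proofsec}

Whenever $\FS_\pi$ is unramified, we define $s(\pi)\in\cS(G)$ to be the corresponding point. We prove the following assertion by induction on $\dim G_{\rm ad}$, for all $F$ at once.
\begin{enumerate}
\item[($\dagger$)] For every $\pi\in\Pi_{\rm u}(G/F)$, the parameter $\FS_\pi$ is unramified, and $s(\pi)=\sL(\pi\otimes\chi)$ for some $\chi$ in the image of $\Xw(G_{\rm ad})$.
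\end{enumerate}
It is clear for tori.

\subsection{Reduction to simple adjoint groups}
By \S\ref{notation} and (L1), some weakly unramified twist of $\pi$ occurs in the pull-back of a unipotent representation of $G_{\rm ad}(F)$. So ($\dagger$) for $G_{\rm ad}$ implies ($\dagger$) for $G$. Using products and restriction of scalars, we may assume that $G$ is adjoint and absolutely simple. We treat all its inner forms together. For such groups, ($\dagger$) says that $\FS_\pi$ is unramified and that $s(\pi)$ and $\sL(\pi)$ have the same image in $\cS(G_{\rm sc})$.

\subsection{Non-supercuspidal representations}\label{nonsc}
If $\pi$ is not supercuspidal, then $\FS_\pi$ is unramified by the induction hypothesis for its supercuspidal support. It remains to prove that $s=\sL$ on each unipotent Bernstein component $[M,\tau]$ of $G_{\rm sc}$ with $M\neq G_{\rm sc}$.

In the notation of \S\ref{heckesec}, take $\tau=\tau_{t_{\rm St}}$. By induction, $s(\tau)=\sL(\tau\otimes\chi)$ for a weakly unramified character $\chi$ of finite order. Since $\pi_1(M)$ is a permutation module, $\pi_1(M)_{I_F}$ is torsion-free, and so $\chi$ is unramified. Thus $\tau\otimes\chi=\tau_t$ with $|t|=|t_{\rm St}|$.

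The image of $s_t=s(\tau)$ in $\cS(G_{\rm sc})$ is the Fargues--Scholze parameter of the discrete series given by the Steinberg module of $\mathcal H$. By (L1) and (L2), that representation occurs in the pull-back of a unipotent discrete series of $G(F)$. So the image of $s_t$ is discrete, by Proposition \ref{disc}. Lemma \ref{rigid} gives $t=t_{\rm St}$, that is, $s(\tau)=\sL(\tau)$. Twisting and inducing, we get $s=\sL$ on the whole component.

\subsection{Supercuspidal representations}
Let $\pi_0$ be unipotent and supercuspidal. By Proposition \ref{disc}, the point $s_0=s(\pi_0)$ is defined and discrete. Let $\Pi$ be the set of irreducible unipotent tempered representations $\pi$ of the inner forms of $G$ such that $s(\pi)$ has image $\bar s_0$ in $\cS(G_{\rm sc})$.

Every $\pi\in\Pi$ is a discrete series. For non-supercuspidal $\pi$ this follows from \S\ref{nonsc} and (L2), because a bounded parameter $\phi$ is determined by $s_\phi$.

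Let ${\rm pr}$ be the sum of the ${\rm pr}_\varphi$ over the points $\varphi\in\cS(G)$ above $\bar s_0$. By Proposition \ref{fx}, we have ${\rm pr}\,f_x=\sum_{\pi\in\Pi}\epsilon_\pi d_\pi(x)\Theta_\pi$. Fix $x>1$, and put
$$
u(x)=\frac{x^{-r/2}\gamma^G_{s_0}(x)}{q^{-r/2}\gamma^G_{s_0}(q)}.
$$
Consider the function
$$
h={\rm pr}\big(f_x-u(x)f_q\big)=\sum_{\pi\in\Pi}\epsilon_\pi\big(d_\pi(x)-u(x)d_\pi(q)\big)\Theta_\pi.
$$
It is stable, by Propositions \ref{avprop} and \ref{fx}(a). By \S\ref{nonsc} and Proposition \ref{generic}, the coefficient of each non-supercuspidal $\pi$ is zero. So Proposition \ref{key} applies to $h$. As ${\rm pr}$ is an orthogonal projection, we obtain
$$
\langle h,h\rangle=\langle h,\,f_x-u(x)f_q\rangle=0.
$$
Hence $d_{\pi_0}(x)=u(x)\,d_{\pi_0}(q)$ for all $x>1$.

Let $(K,\xi)$ be a cuspidal unipotent type in $\pi_0$. Only conjugates of $(K,\xi)$ contribute to \eqref{dpi}, so $d_{\pi_0}\doteq\delta_\xi$. Therefore $\delta_\xi\doteq\gamma^G_{s_0}$. By (L4), $s_0$ and $\sL(\pi_0)$ have the same image in $\cS(G_{\rm sc})$. This proves ($\dagger$).

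\subsection{End of the proof of Theorem \ref{main}}
Part (A) is contained in ($\dagger$). For (B), fix a Bernstein component $[M,\tau]$. Both $s$ and $\sL$ are given by morphisms from the torus of unramified characters of $M(F)$ to $\cS(G)$. For each $\chi$ in the finite group $\Xw(G_{\rm ad})$, the locus where $s=\chi\cdot\sL$ is closed. By ($\dagger$) these loci cover the torus, so one of them is the whole torus.

The same $\chi$ then works for every $\Xw(G)$-twist of the component. Choose $\chi_\pi$ to be constant on $\Xw(G)$-orbits of components. Then $\pi\mapsto\pi\otimes\chi_\pi$ is a permutation. This proves (B), and hence the description of the fibers in (C).

If $G$ is quasi-split, the Iwahori-spherical representations already give all of $\cS(G)$ \cite[Prop.~6.1]{Ha15}. Otherwise the image of $s$ is a finite union of images of tori of dimension at most ${\rm rk}_FG$, and ${\rm rk}_FG<{\rm rk}_FG^*=\dim\cS(G)$. This proves (C). The agreement with Haines' map is checked in \S\ref{parahoric}.\qed

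\subsection{Proof of Theorem \ref{stab}}
In the chosen normalization, $\Pi_\phi(G)$ is the set of unipotent discrete series $\pi$ of $G(F)$ with $\FS_\pi=s_\phi$. By (L3), $d_\pi(q)$ is proportional to $\dim\rho_\pi$ on this set. So on the elliptic set of $G(F)$, the sum in the theorem is a multiple of ${\rm pr}_{s_\phi}f_q$. This function is stable by Propositions \ref{avprop} and \ref{fx}. We conclude by (E5).\qed

\section{Relation with parahoric Satake parameters}\label{parahoric}

That $s$ extends Haines' map is the theorem of Li \cite{Li}. For completeness we note how it follows from Proposition \ref{avprop}.

A parahoric-spherical $\pi$ has supercuspidal support $(M,\chi)$, where $M$ is a minimal Levi subgroup and $\chi\in\Xw(M)$. Let $M^*$ be the quasi-split inner form of $M$, and let $B^*$ be a Borel subgroup of $M^*$, with modulus character $\delta_{B^*}$. Haines' parameter is the image in $\cS(G)$ of $\chi\,\delta_{B^*}^{-1/2}\rtimes\Phi$ \cite[\S\S9, 11]{Ha15}.

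The stable average of the trivial character of $M_{\rm ad}(F)$ is a nonzero constant function. So it is not orthogonal to the trivial character of $M^*_{\rm ad}(F)$. By Proposition \ref{avprop}, the two trivial representations have the same Fargues--Scholze parameter, namely $\delta_{B^*}^{-1/2}\rtimes\Phi$. Pulling back to $M$, twisting by $\chi$ and inducing, we find that $s(\pi)$ is Haines' parameter.

\begin{Remark}
Theorem \ref{main}(C) describes the fibers of $s$, since $s$ need not be injective even on the representations spherical for one special maximal parahoric subgroup. Take for $G$ the non-split form of ${\rm SO}_5$. Then $\Xw(M)=\C^\times\times\{\pm1\}$, and the relative Weyl group inverts the first coordinate. The parameter of $(z,\varepsilon)$ has eigenvalues $z^{\pm1}$ and $\varepsilon q^{\pm1/2}$ in ${\rm Sp}_4(\C)$. So $(-q^{1/2},1)$ and $(q^{1/2},-1)$ give different spherical representations with the same parameter. Thus the injectivity in \cite[Thm.~1.1(A)]{Ha15}, as originally stated, fails for this group; that article has a published correction \cite{Ha17}. We have not used this injectivity.
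\end{Remark}

\end{document}
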